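\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{problem}{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\Lay}{\mathcal L}

\begin{document}
\title{On the maximum number of tangencies between two families\\ of disjoint curves and among pseudo-circles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ben-Dan and Pinchasi, and later Pach, Suk and Treml, studied the maximum number of tangencies between two families, each consisting of $n$ pairwise disjoint curves. In 1973 Erd\H{o}s and Gr\"unbaum asked for the maximum number of tangencies among $n$ pseudo-circles. For both problems the best known bounds were $\Omega(n^{4/3})$ and $O(n^{3/2})$. We prove that in both the answer is $n^{4/3+o(1)}$. No monotonicity, groundedness or algebraicity is assumed, and in the first problem two curves may cross arbitrarily often. It follows that $n$ points and $n$ pseudo-circles have $O(n^{4/3+\eps})$ incidences. All of these bounds are derived from one theorem on pairs of $ABAB$-free set families.
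\end{abstract}

\section{Introduction}

Counting touching pairs of curves is a recurring task in Combinatorial Geometry, closely tied to unit distances, point-circle incidences and levels in arrangements. The standard way to obtain many tangencies is to take $n$ points and $n$ lines with $\Theta(n^{4/3})$ incidences and turn every point into a small curve. For several natural classes of curves no better construction is known, while topological arguments stop at $n^{3/2}$. We show that for two central classes the construction has the right exponent.

A \emph{curve} is a Jordan arc or a closed Jordan curve in the plane. Unless stated otherwise, any two curves meet in finitely many points and no point lies on three curves. Two curves \emph{touch}, or form a \emph{tangency}, if they have a single common point and do not cross there. Closed curves any two of which meet at most twice are called \emph{pseudo-circles}.

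\begin{problem}[Ben-Dan and Pinchasi, see Pach, Suk and Treml~\cite{PST}]\label{prob:two}
How many tangencies can there be between $n$ pairwise disjoint red curves and $n$ pairwise disjoint blue curves?
\end{problem}

\begin{problem}[Erd\H{o}s and Gr\"unbaum~\cite{EG}, see also~{\cite[\S7.1]{BMP}}]\label{prob:circ}
How many tangencies can there be among $n$ pseudo-circles?
\end{problem}

Ackerman and Keszegh~\cite{AK} survey the state of both problems. The lower bound is $\Omega(n^{4/3})$ in each case; for Problem~\ref{prob:two} it is due to Keszegh and P\'alv\"olgyi~\cite{KP}. The upper bounds come from drawing the tangency graph with no self-crossing $4$-cycle, or from a parity version of this condition. Following Pinchasi and Radoi\v{c}i\'c~\cite{PR} and Marcus and Tardos~\cite{MT}, Janzer, Janzer, Methuku and Tardos~\cite{JJMT} showed that such graphs have $O(n^{3/2})$ edges. This approach cannot go further, since there are $C_4$-free graphs with that many edges. We determine the exponent in both problems.

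\begin{theorem}\label{thm:two}
For every $\eps>0$, there are $O_\eps(n^{4/3+\eps})$ tangencies between any $n$ pairwise disjoint red curves and any $n$ pairwise disjoint blue curves.
\end{theorem}

\begin{theorem}\label{thm:circ}
For every $\eps>0$, there are $O_\eps(n^{4/3+\eps})$ tangencies among any $n$ pseudo-circles.
\end{theorem}

Theorem~\ref{thm:circ} also gives a nearly tight incidence bound, to be compared with the classical $O(n^{7/5})$ bound of Clarkson et al.~\cite{CEGSW}.

\begin{corollary}\label{cor:inc}
Let $\C$ be a family of $n$ pseudo-circles, any two of which are disjoint or cross twice, where many curves may pass through one point. Then any $n$ points have $O_\eps(n^{4/3+\eps})$ incidences with $\C$.
\end{corollary}

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
& lower bound & previous upper bound & this paper\\ \hline
two families of disjoint curves & $\Omega(n^{4/3})$ & $O(n^{3/2})$ & $O(n^{4/3+\eps})$ (Section~\ref{sec:two})\\ \hline
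pseudo-circles & $\Omega(n^{4/3})$ & $O(n^{3/2})$ & $O(n^{4/3+\eps})$ (Section~\ref{sec:circ})\\ \hline
\end{tabular}
\caption{The maximum number of tangencies.}
\end{table}

\paragraph{A theorem on set families.}
Let $X$ be a finite linearly ordered set. A family of subsets of $X$, with repetitions allowed, is \emph{$ABAB$-free}~\cite{KP19,AKP} if there are no members $a,a'$ and points $x_1<x_2<x_3<x_4$ with $x_1,x_3\in a\setminus a'$ and $x_2,x_4\in a'\setminus a$. A \emph{system} $(R,B,E)$ consists of an $ABAB$-free family $R$ of \emph{red} sets, an $ABAB$-free family $B$ of \emph{blue} sets, and a set $E\subseteq R\times B$ of \emph{edges}. Each edge $e=(r,b)$ comes with an interval $I_e$ of $X$ such that
\[
\emptyset\ne r\cap b\subseteq I_e,
\]
and edges with a common endpoint have disjoint intervals. Nothing is assumed about red-blue pairs that are not edges. Let $t(n)$ be the maximum number of edges in a system with at most $n$ sets of each color.

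\begin{theorem}\label{thm:main}
For every $\eps>0$ we have $t(n)=O_\eps(n^{4/3+\eps})$.
\end{theorem}

In particular, this bounds the number of points of $X$ that are the only common point of some red set and some blue set. Only this special case is used for curves, but the proof needs the version with intervals.

\paragraph{Related work.}
For $x$-monotone curves the answer to Problem~\ref{prob:two} is $\Theta(n\log n)$~\cite{PST,KP}. For doubly-grounded curves, Keszegh and P\'alv\"olgyi~\cite{KP} derived an $O(n^{4/3})$ bound from a conjecture of Pach and Tardos on $0$-$1$ matrices. Pairwise intersecting pseudo-circles have only linearly many tangencies~\cite{lenses,digons}. For $1$-intersecting arcs, Ackerman and Keszegh~\cite{AK} proved the bound $O(n^{5/3})$, and $O(n^{3/2})$ in the grounded case.

Tamaki and Tokuyama~\cite{TT} related the cutting of curves into pseudo-segments to families of non-overlapping lenses, and our systems generalize such families. Very recently Chan and Zheng~\cite{CZ} broke the exponent $3/2$ for cutting genuine circles and parabolas. They obtained $O(n^{13/9+\eps})$ pieces, and consequently $O(n^{61/45+\eps})$ point-circle incidences. Their proof uses polynomial partitioning, which is not available for our curves.

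Our proof uses random sampling as in Clarkson and Shor~\cite{CS}. The idea of examining a hypothetical extremal configuration at many scales is familiar from work on the Kakeya problem, see, e.g.,~\cite{WZ}.

\paragraph{Organization.}
Section~\ref{sec:tools} collects the tools. Sections~\ref{sec:two} and~\ref{sec:circ} deduce the geometric results from Theorem~\ref{thm:main}, which is proved in Section~\ref{sec:main}.

\section{Notations and Tools}\label{sec:tools}

As usual, we may take all curves to be polygonal. A touching pair can be \emph{detached}, that is, made disjoint by a local change that affects no other pair.

Two sets $a,a'\subseteq X$ form a \emph{lens} in an interval $J$ if there are $x<y<z$ in $J$ with $y\in a\setminus a'$ and $x,z\in a'\setminus a$. We call $a$ the \emph{inner} set and $a'$ the \emph{outer} set. If $J$ is not mentioned then $J=X$, and the number of lenses of a family is the number of pairs that form a lens. We say that $a$ \emph{precedes} $a'$ if the first point of their symmetric difference belongs to $a$. With equal sets ordered arbitrarily, this is a linear order. The following facts are immediate from the definitions.

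\begin{observation}\label{obs}
Let $a,a'$ be members of an $ABAB$-free family.
\begin{enumerate}
\item[(i)] If they form a lens in $J$ with inner set $a$, then $a\setminus a'\subseteq J$ and $a'$ precedes $a$.
\item[(ii)] If $a$ precedes $a'$ and they form no lens, then $a\setminus a'$ lies entirely to the left of $a'\setminus a$.
\item[(iii)] The complements of the members form an $ABAB$-free family with the same lenses, with inner and outer sets exchanged.
\end{enumerate}
\end{observation}

Our $ABAB$-free families will come from the next lemma; compare~\cite{AKP}.

\begin{lemma}\label{lem:fan}
Let $\gamma_1,\gamma_2,\ldots$ be finitely many arcs on the sphere that start at a point $o$ and are otherwise disjoint, numbered in their cyclic order around $o$. Let $\A$ be a family of sets avoiding $o$ such that $a\setminus a'$ is path-connected or empty for all $a,a'\in\A$. Then the sets $\{i: \gamma_i\cap a\neq\emptyset\}$, $a\in\A$, form an $ABAB$-free family.
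\end{lemma}

\begin{proof}
Suppose that $i<j<k<l$, that $\gamma_i,\gamma_k$ meet $a$ but not $a'$, and that $\gamma_j,\gamma_l$ meet $a'$ but not $a$. An arc in $a\setminus a'$ and initial parts of $\gamma_i$ and $\gamma_k$ form a Jordan curve that avoids $a'$ and separates $\gamma_j\setminus\{o\}$ from $\gamma_l\setminus\{o\}$. But $a'\setminus a$ connects these two arcs.
\end{proof}

Matou\v{s}ek~\cite{Mat} proved that every string graph with $m\ge2$ edges has a set of $O(\sqrt m\log m)$ vertices whose removal leaves components with at most $2/3$ of the vertices each. We use this as follows.

\begin{lemma}\label{lem:sparse}
Let $4/3<\kappa\le2$, let $n$ be large and let $n^{-1/10}\le\theta\le(\log n)^{-5}$. Let $\C$ be a family of at most $n$ curves in which any $z<n$ curves have at most $Mz^\kappa$ tangencies. If the curves, or the closed disks that they bound, have at most $\theta^4n^2$ intersecting pairs, then $\C$ has $O(\theta^{1/3}Mn^\kappa)$ tangencies.
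\end{lemma}

\begin{proof}
In the intersection graph, repeatedly remove a separator from every component with more than $\theta n$ vertices. There are $O(\log n)$ rounds, each involving at most $1/\theta$ components. By the Cauchy--Schwarz inequality the set $S$ of removed vertices has size $O(\theta^{3/2}n\log^2n)\le\theta n$. Gather the final components into $O(1/\theta)$ groups of size at most $2\theta n$. Every touching pair lies in the union of $S$ and one group, so there are $O(\theta^{\kappa-1}Mn^\kappa)$ such pairs.
\end{proof}

We also need two known facts on pseudo-circles.

\begin{lemma}[{\cite[Section 4]{AKP}}]\label{lem:ray}
Suppose that finitely many pseudo-circles, any two disjoint or crossing twice, all surround a point $p$. Then through every other point there is an arc from $p$ to infinity that meets each of them exactly once.
\end{lemma}

\begin{lemma}[\cite{KLPS,CS}]\label{lem:depth}
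If no point lies in more than $h$ of the closed disks bounded by $n$ pseudo-circles, then $O(hn)$ pairs of these disks intersect.
\end{lemma}

\section{Two families of disjoint curves}\label{sec:two}

We first treat the case in which each family is attached to a curve of the other color. The curves may pass through these two curves any number of times.

\begin{proposition}\label{prop:anchored}
In the setting of Theorem~\ref{thm:two}, let $\rho$ be a red curve and let $\beta$ be a blue curve disjoint from it. Let $R$ be the red curves that meet $\beta$, and let $B$ be the blue curves that meet $\rho$. Then there are at most $t(n)$ tangencies between $R$ and $B$.
\end{proposition}

\begin{proof}
Closed curves can be opened at a point that lies on no other curve. Thicken all curves into thin closed disks, so that disjoint curves stay disjoint and a touching pair from $R\times B$ shares a single boundary point. We may assume that $\partial\beta$ is transversal to the boundaries of the disks in $R$.

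The disks in $R$ are disjoint, so their complement is connected. Follow a path in this complement from $\rho$ until it first reaches $\beta$. Apply a homeomorphism of the sphere that sends the last point of the path to infinity and $\beta$ to the lower half-plane. Let $H$ be the open upper half-plane. Now $\rho$ and the disks in $B$ lie in $H$, and for every $r\in R$ the disk $\rho$ lies in the unbounded component $U_r$ of $H\setminus r$.

The boundary of $U_r$ consists of parts of the $x$-axis and of disjoint arcs of $\partial r$ with endpoints on the axis. These arcs are pairwise disjoint also for different $r$. After another homeomorphism we may therefore assume that they are all semicircles, and that the touching points have distinct $x$-coordinates. The set $r\cap H$ is contained in the closed half-disks bounded by the semicircles of $r$.

Let $X$ be the set of touching points between $R$ and $B$, ordered from left to right. For $r\in R$ let $r^*$ consist of the points of $X$ whose upward vertical ray meets $r$. For $b\in B$ let $b^*$ consist of those whose downward vertical ray meets $b$. By Lemma~\ref{lem:fan}, with $o=\infty$, both families are $ABAB$-free.

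Suppose that $r$ touches $b$ at $x$, so that $x\in r^*\cap b^*$. The set $b\setminus\{x\}$ is connected, avoids $r$ and meets $\rho$, hence it lies in $U_r$. Thus $x$ is the only point of $b$ in the half-disks of $r$. If $x'\in r^*\cap b^*$, then $x'$ lies in one of these half-disks, and so does the point at which its downward ray meets $b$. That point is $x$, so $x'=x$. Therefore the touching pairs, with intervals $\{x\}$, are the edges of a system.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Fix $4/3<\kappa\le 2$. We show by induction on the total number $n$ of curves that there are at most $Mn^\kappa$ tangencies. Choosing $M\ge1$ large, we may assume that $n$ is large. Put $\theta=(\log n)^{-6}$, and call a curve \emph{heavy} if it meets at least $\theta^4n$ curves.

Suppose first that no two heavy curves touch. Apply Lemma~\ref{lem:sparse} to the non-heavy red curves together with all blue curves, and again with the colors exchanged. This gives $O(\theta^{1/3}Mn^\kappa)\le Mn^\kappa$ tangencies.

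Otherwise, detach a touching pair of heavy curves, a red $\rho$ and a blue $\beta$. Let $R_1$ be the red curves that meet $\beta$ and let $R_0$ be the other red curves. Starting with $\rho$, select curves of $R_0$ as long as there is one that meets at least $\theta^{52}n$ blue curves not met by those already selected. Let $B_0$ be the blue curves met by the selected curves and let $B_1$ be the other blue curves.

At most $\theta^{-52}+1$ curves are selected. By Proposition~\ref{prop:anchored} and Theorem~\ref{thm:main}, there are $O(\theta^{-52}t(n))=o(\theta^4n^\kappa)$ tangencies between $R_1$ and $B_0$. The family $R_0\cup B_1$ has at most $\theta^{52}n^2$ intersecting pairs. By Lemma~\ref{lem:sparse}, applied with $\theta^{13}$, it has $O(\theta^{13/3}Mn^\kappa)=o(\theta^4Mn^\kappa)$ tangencies.

Finally, $R_0\cup B_0$ and $R_1\cup B_1$ partition the curves, and each has at most $(1-\theta^4/2)n$ curves, since $|R_1|,|B_0|\ge\theta^4n-1$. By induction they have together at most
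\[
(1-\theta^4/2)^{\kappa-1}Mn^\kappa\le(1-\theta^4/6)Mn^\kappa
\]
tangencies. The total, including the detached pair, is at most $Mn^\kappa$.
\end{proof}

\section{Pseudo-circles}\label{sec:circ}

We may assume that any two of the pseudo-circles are disjoint, touch, or cross twice. Indeed, a pair with two non-crossing common points is not counted and can be made disjoint.

\begin{proposition}\label{prop:stabbed}
Let $\C$ be a family of at most $n$ pseudo-circles, and let $\C'\subseteq\C$ consist of curves that surround a common point $p$. Then at most $4t(n)$ tangencies involve a curve of $\C'$.
\end{proposition}

\begin{proof}
Move $p$ slightly so that it lies on no curve. Color each curve of $\C'$ red with probability $1/2$, and color all other curves of $\C$ blue. For some outcome, at least half of the tangencies in question are red-blue. Detach all monochromatic touching pairs.

We work on the sphere, where every red curve separates $p$ from $\infty$. For at least half of the red-blue tangencies, the side of the red curve that does not contain the blue curve contains the same point $o\in\{p,\infty\}$. Let $X$ be the set of these touching points. Replace each red curve by its closed side that contains $o$, and each blue curve by its closed side that avoids $o$. Then each $x\in X$ is the only common point of a red disk $r_x$ and a blue disk $b_x$.

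By Lemma~\ref{lem:ray}, each $x\in X$ can be joined to $o$ by an arc $\gamma_x$ that, traversed from $x$, never leaves a red disk. In particular $\gamma_x\subseteq r_x$. We can make these arcs disjoint apart from $o$ by drawing them one at a time: when a new arc is about to hit an earlier one, let it run alongside that arc to $o$. The new arc still never leaves a red disk.

Order $X$ according to the arcs around $o$, and put
\[
r^*=\{x:\gamma_x\subseteq r\},\qquad b^*=\{x:\gamma_x\cap b\ne\emptyset\}.
\]
The difference of two disks of the same color is path-connected or empty. Lemma~\ref{lem:fan} thus applies to the blue disks and to the complements of the red disks, so both families are $ABAB$-free. If $x'\in r_x^*\cap b_x^*$, then $\gamma_{x'}$ contains a point of $r_x\cap b_x=\{x\}$, and so $x'=x$. Hence $r_x^*\cap b_x^*=\{x\}$ and $|X|\le t(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circ}]
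Again we prove the bound $Mn^\kappa$ by induction, with $n$ large and $\theta=(\log n)^{-6}$. As long as some point is surrounded by at least $\theta^5n$ of the remaining curves, remove these curves. By Proposition~\ref{prop:stabbed} and Theorem~\ref{thm:main}, at most $4\theta^{-5}t(n)=o(n^\kappa)$ tangencies involve a removed curve. By Lemma~\ref{lem:depth} the disks bounded by the remaining curves have $O(\theta^5n^2)$ intersecting pairs. So these curves have $O(\theta^{1/3}Mn^\kappa)$ tangencies by Lemma~\ref{lem:sparse}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inc}]
The curves through one of the given points pairwise cross there, so locally we may take them to be diameters of a small disk. Add a tiny concentric circle, and shift each diameter slightly so that it touches this circle. Any two of the shifted arcs still cross once. After perturbing all other multiple points we have $2n$ pseudo-circles with a tangency for every incidence.
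\end{proof}

\section{A Szemer\'edi--Trotter-type theorem for $ABAB$-free families}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. We first show that a system with few lenses can be split as efficiently as a point-line configuration. It follows that a counterexample must have many lenses at every scale, and these lenses are themselves edges of new systems. We then find a scale at which two groups of sets form many lenses with each other, while neither group has a lens of its own that is visible to the other. This contradicts the first part.

\subsection{Two decomposition lemmas}

The first lemma is a form of shallow cutting~\cite{Mat92}.

\begin{lemma}\label{lem:clusters}
Suppose that each of the $m$ sets of an $ABAB$-free family is in at most $h$ lenses, where $h\ge1$. Then there are subfamilies, called \emph{clusters}, of size at most $18h$ each and of total size $O(m\log^2m)$, such that the two sets of every lens lie in a common cluster.
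\end{lemma}

\begin{proof}
Consider the order of precedence, and the analogous order defined by the last point of the symmetric difference. The outer set of a lens comes first in both. Halve the first order recursively, and then the second, as in a range tree. This covers the pairs $(a,a')$ in which $a'$ comes first in both orders by products $\A\times\A'$ of such pairs, with every set in $O(\log^2m)$ products. It suffices to find clusters of total size $O(z)$ for one product, where $z=|\A|+|\A'|$.

Call a set \emph{active} at $y$ if it is in $\A$ and contains $y$, or it is in $\A'$ and omits $y$. Let $Y$ be the set of points at which both families have an active set. At such a point any two active sets from different families form a lens, so each family has at most $h$ active sets. Conversely, the two sets of a lens in $\A\times\A'$ are active at a common point of $Y$.

Divide $Y$ into consecutive blocks, closing a block once at least $16h$ sets are active somewhere in it. These sets form the cluster of the block, and there are at most $18h$ of them. Let $g$ be the number of blocks and let $W$ be the total size of their clusters. If $g\le 1$ then $W\le z$, so assume that $g\ge2$.

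Sample each set of $\A$ with probability $p=1/(2h)$. For each point of $Y$ at which exactly one sampled set is active, write down that set. The resulting sequence has no alternation of length four. By the bound on Davenport--Schinzel sequences of order two, it changes its symbol at most $2p|\A|$ times in expectation. A set of $\A$ in the cluster of a block is written down in that block with probability at least $p(1-p)^h\ge p/2$. Hence $\A$ contributes at most $(2/p)(2p|\A|+g)$ to $W$. The same holds for $\A'$, so
\[
16h(g-1)\le W\le4z+8hg .
\]
Since $z\ge16h$, this gives $hg\le z$ and $W\le12z$.
\end{proof}

The second lemma is a variant of the usual decomposition of a graph into expanders. Consider a bipartite graph together with an arbitrary relation, called \emph{meeting}, between its two sides. An ordered pair of edges $(r,b),(r',b')$ is \emph{tied} if the statements ``$r$ meets $b'$'' and ``$r'$ meets $b$'' are both true or both false.

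\begin{lemma}\label{lem:tied}
A bipartite graph with edge set $E\neq\emptyset$ has vertex-disjoint subgraphs whose edge sets $E_i$ satisfy $\sum|E_i|\ge|E|/2$, such that each $E_i$ contains at least $\phi|E_i|^2$ tied pairs, where $\phi=\Omega(1/\log(2|E|))$.
\end{lemma}

\begin{proof}
If two edges are not tied, say that $(r,b)$ \emph{beats} $(r',b')$ when $r$ meets $b'$. Then exactly one of the two beats the other.

Let $\phi\le1/25$, and suppose that a subgraph with $z$ edges has fewer than $\phi z^2$ tied pairs. Among any $u\ge z/3$ edges there are at least $(u^2-\phi z^2)/2>uz/10$ wins. So fewer than $z/3$ edges beat fewer than $z/10$ edges, and likewise fewer than $z/3$ edges are beaten by fewer than $z/10$ edges. Fewer than $z/4$ edges are tied with more than $4\phi z$ edges. Choose an edge $f=(r',b')$ of none of these three kinds, and let
\[
S=\{r: r\text{ meets }b'\}\cup\{b: r'\text{ does not meet }b\}.
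\]
The edges inside $S$ are those that beat $f$, the edges outside $S$ are those beaten by $f$, and the remaining edges are tied with $f$. So deleting at most $4\phi z$ edges splits the subgraph into two parts with at most $0.9z$ edges each.

Repeat this as long as possible. The recursion has depth $O(\log(2|E|))$, so for a suitable $\phi$ at most half of the edges are deleted.
\end{proof}

\subsection{Systems with few lenses}

From now on $n$ is large and all systems have at most $n$ sets of each color. Fix a constant $0<\zeta<1/2$ and put
\[
\delta=n^{-\zeta},\qquad s=\lceil n^{\zeta^3}\rceil ,
\]
so that $\delta\le s^{-4}$. We write $A\lesssim A'$ if $A\le A'(\log n)^{O(1)}$, where the exponent may depend on $\zeta$ and on the other constants fixed below. A system with $m$ red and $q$ blue sets has \emph{size} $\max\{m,q\}$ and \emph{weight}
\[
m^{4/3}+q^{4/3}+s(mq)^{2/3}.
\]
The weight of a system of size $k$ lies between $k^{4/3}$ and $3sk^{4/3}$. The next lemma also holds with the colors exchanged.

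\begin{lemma}\label{lem:split}
Let $(R,B,E)$ be a system with $m=|R|\ge q=|B|\geq 1$ and $|E|\ge s^3m$, in which $R$ has at most $\delta^2m^2$ lenses. Then there are subsystems $(R_i,B_i,E_i)$ with the following properties.
\begin{enumerate}
\item[(a)] The families $R_i$ are pairwise disjoint and $|R_i|\lesssim m/s$.
\item[(b)] For every blue set $b$ there are pairwise disjoint intervals $J_i(b)$, one for each $i$ with $b\in B_i$, such that $I_e\subseteq J_i(b)$ for all edges $e\in E_i$ at $b$.
\item[(c)] Their total weight is $\lesssim$ the weight of $(R,B,E)$.
\item[(d)] Either $\sum|E_i|\gtrsim|E|$, or $\sum|E_i|\gtrsim|E|/s^3$ and $|R_i|\le18\delta m$ for all $i$. If $R$ has no lenses, then the first alternative holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Every blue set will belong to at most $s$ subsystems, so $\sum|B_i|^{4/3}\le sq^{4/3}\le s(mq)^{2/3}$. For (c) it is therefore enough to ensure that
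\begin{equation}\label{eq:pot}
\sum_i(|R_i||B_i|)^{2/3}\lesssim(mq)^{2/3}.
\end{equation}

\emph{Step 1: exceptional red sets.}
Discard the red sets that are in more than $\delta m$ lenses, and apply Lemma~\ref{lem:clusters} to the others with $h=\delta m$. (If $\delta m<1$, no lenses remain and no clusters are needed.) Then discard the red sets that lie in more than $s$ clusters or have more than $s|E|/m$ edges. In all, $\lesssim m/s$ sets are discarded. If they carry half of the edges, then together with $B$ they form a single subsystem as required. Otherwise we continue with the remaining edges.

\emph{Step 2: tangled blue sets.}
Call a blue set of degree $d$ \emph{tangled} if one of its neighbors forms lenses with at least $d/(10s)$ of its other neighbors. Then some cluster contains at least $d/(10s^2)$ of its neighbors.

Suppose that the tangled sets carry half of the remaining edges. Assign each of them to such a cluster, and assign each red set to a random cluster containing it. For some outcome, $\Omega(|E|/s^3)$ edges join two sets assigned to the same cluster. The resulting subsystems have no sets in common, so~\eqref{eq:pot} holds, and we have the second alternative of (d). Otherwise delete the tangled sets. At least $|E|/4$ edges remain.

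\emph{Step 3: bands.}
Divide $R$, in order of precedence, into $s$ consecutive \emph{bands} of at most $\lceil m/s\rceil$ sets. The edges at a blue set $b$ are ordered by their intervals. If $b$ has degree $d$, delete its last $\lceil d/(10s)\rceil$ edges into each band, or all of them if there are fewer. As $sq\le|E|/s^2$, there remain $\Omega(|E|)$ edges.

We claim that the bands now appear in non-decreasing order along $b$. Otherwise a remaining edge $(r,b)$ comes before at least $d/(10s)$ deleted edges $(r',b)$ such that $r'$ precedes $r$. The intervals of these edges are disjoint, so $r\cap b\subseteq r\setminus r'$ lies to the left of $r'\cap b\subseteq r'\setminus r$. By Observation~\ref{obs}(ii), $r$ forms a lens with each such $r'$. Then $b$ is tangled, a contradiction.

Consequently (a) and (b) will hold if we take vertex-disjoint subgraphs within each band.

\emph{Step 4: counting tied pairs.}
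For some $\Delta\geq 1$, the pairs (blue set, band) that are joined by more than $\Delta/2$ and at most $\Delta$ edges carry a set $E'$ of $\gtrsim|E|$ edges. Note that $|E'|\le qs\Delta$.

Say that $r$ meets $b$ if $r\cap b\ne\emptyset$, and in that case fix a point $y(r,b)\in r\cap b$. Call an ordered pair $e=(r,b)$, $f=(r',b')$ of edges of $E'$ \emph{bad} if $r$ and $r'$ form a lens, or if one of $y(r,b')$ and $y(r',b)$ exists and lies in $I_e\cup I_f$. Given $r$ and $f$, at most one edge $e$ at $r$ has $y(r,b')\in I_e$, and the other three conditions of this kind are counted similarly. By Step~1, the number of bad pairs is at most
\[
s\delta|E|^2+2(m+q)|E|\le5|E|^2/s^3 .
\]

Fix blue sets $b,b'$. Suppose that for each of seven bands $i$ we have a tied pair $e_i=(r_i,b)$, $f_i=(r_i',b')$ in that band. We claim that some pair $(e_i,f_j)$ is bad. Assume not. Four of the tied pairs are of the same kind; number their bands $1,2,3,4$ in order.

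If $r_i$ misses $b'$ and $r_i'$ misses $b$ in these four bands, consider the points
\[
y_1=y(r_1,b),\quad y_2=y(r_2',b'),\quad y_3=y(r_3,b),\quad y_4=y(r_4',b').
\]
Here $y_1,y_3$ lie in $b\setminus b'$ and outside $r_2',r_4'$, while $y_2,y_4$ lie in $b'\setminus b$ and outside $r_1,r_3$.

If instead $r_i$ meets $b'$ and $r_i'$ meets $b$, consider the points
\[
y_1=y(r_1,b'),\quad y_2=y(r_2',b),\quad y_3=y(r_3,b'),\quad y_4=y(r_4',b).
\]
We have $y_1\notin b$, since otherwise $y_1\in I_{e_1}$. We have $y_1\notin r_2'$, since otherwise $y_1\in I_{f_2}$. Arguing in the same way for the other points, $y_1,y_3$ lie in $b'\setminus b$ and outside $r_2',r_4'$, while $y_2,y_4$ lie in $b\setminus b'$ and outside $r_1,r_3$.

In both cases each of $r_1,r_2',r_3$ precedes the next set in the list $r_1,r_2',r_3,r_4'$ and forms no lens with it. Observation~\ref{obs}(ii) gives $y_1<y_2<y_3<y_4$. This is impossible since $B$ is $ABAB$-free, and the claim follows.

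Now pick, independently in every band, at most one edge of $E'$ at $b$ and at most one at $b'$, each edge with probability $1/\Delta$. By the claim, the number of bands in which a tied pair is picked is at most $6$ plus $s$ times the number of bad pairs picked. Take expectations, multiply by $\Delta^2$ and sum over $b$ and $b'$. We find that the number of tied pairs of $E'$ within a common band is at most
\[
6q^2\Delta^2+5|E|^2/s^2\lesssim q^2\Delta^2 .
\]

\emph{Step 5: the subsystems.}
Apply Lemma~\ref{lem:tied} to the edges of $E'$ in each band. The resulting subgraphs have at least $|E'|/2$ edges in total, and $\sum|E_i|^2\lesssim q^2\Delta^2$. Delete from each subgraph the blue sets of degree less than $\Delta/8$. This costs at most $|E'|/4$ edges, since $E'$ involves at most $2|E'|/\Delta$ pairs (blue set, band). Now $\sum|B_i|^2\lesssim q^2$, and H\"older's inequality gives
\[
\sum_i(|R_i||B_i|)^{2/3}\le\Big(\sum_i|R_i|\Big)^{2/3}\Big(\sum_i|B_i|^2\Big)^{1/3}\lesssim(mq)^{2/3}.\qedhere
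\]
\end{proof}

\begin{corollary}\label{cor:nolens}
Let $G$ be a bipartite graph with at most $N\le n$ vertices on each side. Suppose that $G$ is the graph of a system with no red lenses, and also the graph of a possibly different system with no blue lenses. Then $G$ has $\lesssim s^4N^{4/3}$ edges.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:split} recursively, always to the larger color and in the system in which that color has no lenses. Stop at subgraphs with fewer edges than $s^3$ times their size. Each step divides the product $mq$ by at least $\sqrt s$, so the recursion has bounded depth. Hence the final subgraphs have $\gtrsim|E(G)|$ edges and total weight $\lesssim sN^{4/3}$. Each of them has at most $s^3$ times its weight many edges.
\end{proof}

\subsection{The structure of a counterexample}

Let $\alpha=\limsup\log t(n)/\log n\le2$, and suppose for contradiction that $\gamma=\alpha-4/3>0$. Then
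\begin{equation}\label{eq:apriori}
t(z)\le z^\alpha n^{o(1)}\qquad\text{for all }z\le n,
\end{equation}
and for arbitrarily large $n$ there is a system of size at most $n$ with $n^{\alpha-o(1)}$ edges. Fix such a system. Keeping only one point of $r\cap b$ for every edge, we may assume that $|X|\le n^2$. Put
\[
L=\Big\lceil\frac{3000}{\gamma^2}\Big\rceil,\qquad \eta=\frac{\gamma}{20L},\qquad \zeta=\frac{\eta\gamma}{30},\qquad \sigma=n^{3\eta},\qquad K=\lceil n^{360\eta/\gamma}\rceil .
\]
Divide the sets of each color, in order of precedence, into at most $K$ consecutive \emph{classes} of at most $2n/K$ sets. The classes are fixed once and for all.

A \emph{node} is a subsystem in which every set is given an interval of $X$, its \emph{window}, that contains the intervals of its edges in the node. We \emph{trim} a set by intersecting it with its window. This does not change $r\cap b$ for an edge of the node. A node is \emph{normal} if the following two conditions hold.
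\begin{itemize}
\item Any two windows of the same color are equal or disjoint.
\item The classes of the same color that occur in the node have the same number of sets in it, up to a factor of $2$.
\end{itemize}
The trimmed sets of a normal node form a system, and by the lenses of the node we mean the lenses of this system. The two sets of such a lens have the same window, and the original sets form a lens in that window. A normal node of size $k$ is \emph{wide} if a color with $k$ sets has more than $\delta^2k^2$ lenses.

A node of size $k$ with at least $s^4k$ edges can be \emph{normalized} while keeping a $\gtrsim1$ fraction of its edges. Indeed, cut each window into dyadic intervals, at most two of each length. Only $O(k\log n)$ edges have their interval cut. For each color choose one length, and either the first or the second piece of that length, as the new window; sets with no such piece are deleted. Then, for each color, keep only the classes whose number of sets in the node lies in one dyadic range. There are $(\log n)^{O(1)}$ choices in all, and we take the best one.

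A \emph{layer} is a collection of nodes, all wide in the same color, such that the windows of any one set in different nodes are pairwise disjoint. We also require that there are powers of two $k,D^{\rm r},D^{\rm b}$ such that every node has size in $(k/2,k]$, a number of red classes in $(D^{\rm r}/2,D^{\rm r}]$, and a number of blue classes in $(D^{\rm b}/2,D^{\rm b}]$. Thus, if $D$ is the parameter of a color, every class of that color has at most $4k/D$ sets in a node.

\begin{lemma}\label{lem:sample}
Consider a layer with size parameter $k$, and a family $\A$ of at most $f$ sets of one color, where $f\ge k$. Summed over the nodes of the layer, the number $Y$ of lenses formed by members of $\A$ is at most $n^{o(1)}k^2(f/k)^\alpha$.
\end{lemma}

\begin{proof}
Sample each member of $\A$ with probability $p=1/(2k)$, and let $Z$ be the size of the sample. Call a node \emph{successful} if exactly two of its sets are sampled and they form a lens of the node. The expected number of successful nodes is at least $Yp^2(1-p)^k\ge Yp^2/2$.

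Take the sampled sets as red sets and their complements as blue sets. For every successful node, join the inner set to the complement of the outer set, and use their common window as the interval. By Observation~\ref{obs} and the disjointness of the windows, this is a system. So by~\eqref{eq:apriori},
\[
Yp^2/2\le\mathbb E\,t(Z)\le n^{o(1)}(\mathbb EZ^2)^{\alpha/2}\le n^{o(1)}(f/k)^\alpha.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:layers}
There are layers $\Lay_1,\ldots,\Lay_{2L}$ with size parameters $k_1,\ldots,k_{2L}$ such that, with $k_0=n$:
\begin{enumerate}
\item[(a)] every node of $\Lay_{\ell+1}$ has a \emph{parent} in $\Lay_\ell$ that contains its sets and edges, and in which the windows of these sets are at least as large;
\item[(b)] $\Lay_\ell$ has at least $n^{\alpha-\zeta}$ edges and at most $n^{3\zeta}(n/k_\ell)^\alpha$ nodes;
\item[(c)] $n^\eta\le k_\ell/k_{\ell+1}\le n^{4\eta/\gamma}$.
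\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lay_0$ consist of the whole system, with all windows equal to $X$. We construct $\Lay_{\ell+1}$ from $\Lay_\ell$.

Consider a node of $\Lay_\ell$. Its original sets form at most $k_\ell^2$ monochromatic lenses. Divide $X$ greedily into maximal intervals in each of which at most $k_\ell^2/\sigma$ of these lenses are formed. Each interval but the last, extended by one point, contains more than $k_\ell^2/\sigma$ lenses, and no lens is counted twice. So there are at most $\sigma+1$ intervals. Replace the node by one node for each interval, intersecting all windows with it. At most $\sigma k_\ell$ edges are lost.

Process each new node recursively, as follows. If it has fewer edges than $s^4$ times its size, call it \emph{poor} and stop. Otherwise normalize it, and stop if it is wide. If it is not wide, apply Lemma~\ref{lem:split} to its trimmed sets, with the larger color in the role of red, and continue with the resulting subsystems. In these the sets of the larger color keep their windows, and the other windows are intersected with the intervals $J_i(b)$. By parts (a) and (b) of Lemma~\ref{lem:split}, the windows of a set in different nodes stay disjoint.

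As in Corollary~\ref{cor:nolens}, the recursion has bounded depth. So the total weight of the final nodes is $\lesssim\sigma$ times that of $\Lay_\ell$, and by induction it is $\lesssim s\sigma^{\ell+1}n^{4/3}$. The edges of the poor nodes and the edges lost at the start therefore number $\lesssim s^5\sigma^{2L}n^{4/3}\le n^{4/3+\gamma/2}$, which is negligible.

Along any branch of the recursion, the second alternative of Lemma~\ref{lem:split}(d) occurs at most $3/\zeta$ times, since it multiplies $mq$ by at most $18\delta$. Hence the wide final nodes keep a $\gtrsim s^{-9/\zeta}$ fraction of the edges of $\Lay_\ell$. By the pigeonhole principle we can select a layer $\Lay_{\ell+1}$ among them that keeps such a fraction as well. Since $18L\zeta^2<\zeta/2$, all $2L$ layers have at least $n^{\alpha-\zeta}$ edges.

A node of $\Lay_{\ell+1}$ has at least $\delta^2k_{\ell+1}^2/4$ lenses and at most $k_\ell^2/\sigma$ lenses. This gives the lower bound in (c). Let $M_\ell$ be the number of nodes of $\Lay_\ell$. By~\eqref{eq:apriori}, and by Lemma~\ref{lem:sample} with $f=n$,
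\[
n^{-2\zeta}(n/k_\ell)^\alpha\le M_\ell\le n^{3\zeta}(n/k_\ell)^\alpha ,
\]
which completes (b). Comparing weights gives $M_{\ell+1}k_{\ell+1}^{4/3}\lesssim s\sigma M_\ell k_\ell^{4/3}$. Hence $(k_\ell/k_{\ell+1})^\gamma\lesssim s\sigma n^{5\zeta}$, which implies the upper bound in (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Choosing a scale.}
The parameters $D^{\rm r}$ and $D^{\rm b}$ lie between $1$ and $2K$, and they do not increase from one layer to the next. So for some $\ell$ with $L\le\ell<2L$, each of them drops from $\Lay_\ell$ to $\Lay_{\ell+1}$ by a factor of at most $(2K)^{2/L}\le n^{\eta\gamma/4}$.

From now on we consider only sets of the color in which $\Lay_{\ell+1}$ is wide. Let $D$ and $D'$ be the parameters of this color in $\Lay_\ell$ and $\Lay_{\ell+1}$, and put $k=k_\ell$, $k'=k_{\ell+1}$ and $N=k/k'$. By Lemma~\ref{lem:layers}(c),
\[
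N\ge n^\eta,\qquad D'\ge DN^{-\gamma/4},\qquad K\ge N^{90},\qquad k\le n^{1-\eta L}\le n/K .
\]

\paragraph{Choosing a node.}
Call a node of $\Lay_\ell$ \emph{pure} if at most $N^{-28}k^2$ of its lenses are formed by two sets of the same class. Apply Lemma~\ref{lem:sample} to every class, with $f=2n/K$. Since $K^{\alpha-1}\ge K^{1/3}\ge N^{30}$, the number of impure nodes is at most
\[
n^{o(1)}N^{28}K^{1-\alpha}(n/k)^\alpha\le n^{o(1)}N^{-2}(n/k)^\alpha .
\]
By~\eqref{eq:apriori} they have at most $n^{\alpha-2\eta+o(1)}$ edges. So most edges of $\Lay_{\ell+1}$ lie in nodes with a pure parent. By Lemma~\ref{lem:layers}(b) and~\eqref{eq:apriori}, some pure node $v$ has at least
\[
P=\lceil n^{-5\zeta}N^\alpha\rceil\le N^2
\]
children. Fix $P$ of them. From now on all sets are trimmed as in $v$.

Each child $w$ has a window $J_w$ that is shared by the sets of at least $\delta^4k'^2/4$ of its lenses. Indeed, let $w$ have size $u>k'/2$, and suppose that the window $J$ belongs to $u_J$ sets, which form $Y_J\le u_J^2$ lenses. Then $\delta^2u^2\le\sum_JY_J\le u\max_J\sqrt{Y_J}$.

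\paragraph{Sampling.}
Sample each set of $v$ with probability
\[
p=\frac{D}{16k'N^{\gamma/4}}\le\frac{D'}{16k'} ,
\]
and let $\A_i$ be the sample from class $i$. A triple $(w,i,j)$ is a \emph{hit} if some lens of the child $w$ with window $J_w$ has its inner set in $\A_i$ and its outer set in $\A_j$. There are at most $PD^2$ hits.

Two classes have at most $8k'/D'$ sets in $w$. So with probability at least $p^2/2$, the two sets of a given lens are the only sampled sets of $w$ from their classes. The expected number of hits is therefore at least
\[
Q=P\delta^4k'^2p^2/8=\Omega\big(\delta^4N^{-\gamma/2}\big)PD^2=\Omega\big(N^{-1/2}\big)PD^2 .
\]

We have $\mathbb E|\A_i|\le4pk/D\le N/4$. By the Chernoff bound, the probability that some $\A_i$ has more than $N$ sets is less than $N^{-2}$. If $D\le N^{12}$, then since $v$ is pure, the probability that some $\A_i$ contains a lens is at most $N^{-28}k^2p^2\le N^{-2}$. Hence we can fix a sample such that there are at least $Q/2$ hits, every $\A_i$ has at most $N$ sets, and, if $D\le N^{12}$, no $\A_i$ contains a lens.

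For each ordered pair of classes $(i,j)$ we define a system $G_{ij}$. Its red sets are the sets of $\A_i$, and its blue sets are the complements of the sets of $\A_j$. For every hit $(w,i,j)$ we choose one lens that witnesses it, and join the inner set to the complement of the outer set by an edge with interval $J_w$. As in Lemma~\ref{lem:sample}, this is a system. Call $(i,j)$ \emph{good} if the graph of $G_{ij}$ satisfies the hypothesis of Corollary~\ref{cor:nolens}.

\paragraph{Most pairs are good.}
If $D\le N^{12}$, then all pairs are good. We show that in any case at most $2N^{10}D$ pairs are not good.

Fix $j$, and let $B$ be the family of complements of the sets of $\A_j$. Divide $X$ into intervals, called \emph{slabs}, so that every $J_w$ is a union of slabs and the traces of $B$ on each slab form a chain under inclusion. Two cuts for each pair in $B$ and two for each child suffice, so there are at most $4N^2$ slabs.

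Let $X^*$ be the set of pairs $(S,b)$, where $S$ is a slab and $b\in B$, ordered by slab and arbitrarily within a slab. For $r\subseteq X$ and $b\in B$ put
\[
r^*=\{(S,b'): r\cap b'\cap S\ne\emptyset\},\qquad b^\circ=\{(S,b'): b'\cap S\subseteq b\cap S\}.
\]
Then $r^*\cap b^\circ$ has a point over $S$ if and only if $r\cap b\cap S\ne\emptyset$. Over each slab any two sets $r_1^*,r_2^*$ are nested, and if $r_1^*\setminus r_2^*$ has a point over $S$, then $r_1\setminus r_2$ has a point in $S$. So every alternation between $r_1^*$ and $r_2^*$ yields the same alternation between $r_1$ and $r_2$. The same is true for the sets $b^\circ$.

Therefore, for every $i$, the sets $r^*$ with $r\in\A_i$ and the sets $b^\circ$ with $b\in B$ form a system on $X^*$ that has the same graph as $G_{ij}$. The interval of an edge consists of the points over its old interval. Note that $X^*$ and the map $r\mapsto r^*$ do not depend on $i$.

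A triple of points of $X^*$ can witness a red lens in this system for at most one class $i$. Indeed, suppose that it witnesses lenses in two classes, with inner sets $a_1,a_2$ and outer sets $a_1',a_2'$, respectively. Then $a_1^*$ and $(a_2')^*$ also form a lens, and hence so do the original sets $a_1$ and $a_2'$. By Observation~\ref{obs}(i), $a_2'$ precedes $a_1$. Likewise $a_1'$ precedes $a_2$. This is impossible, because one of the two classes entirely precedes the other.

Since $|X^*|\le4N^3$, for all but at most $N^{10}$ classes $i$ the graph of $G_{ij}$ is the graph of a system with no red lenses. Symmetrically, fix $i$ and let $\A_i$ play the role of $B$. Using Observation~\ref{obs}(iii), for all but at most $N^{10}$ classes $j$ the graph of $G_{ij}$ is the graph of a system with no blue lenses. So at most $2N^{10}D$ pairs are not good.

\paragraph{The contradiction.}
If $D>N^{12}$, the pairs that are not good account for at most $2N^{10}DP\le2N^{-2}PD^2\le Q/4$ hits. Thus in both cases there is a good pair $(i,j)$ for which $G_{ij}$ has at least
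\[
\frac{Q}{4D^2}=\Omega\big(n^{-9\zeta}N^{4/3+\gamma/2}\big)=\Omega\big(n^{6\zeta}N^{4/3}\big)
\]
edges, where we used $N^{\gamma/2}\ge n^{15\zeta}$. By Corollary~\ref{cor:nolens} it has $\lesssim n^{4\zeta^3}N^{4/3}$ edges. This contradiction shows that $\alpha\le4/3$.\qed

\paragraph{Remarks:}
\begin{itemize}
\item The proof determines the exponent, but it gives no explicit bound on the $n^{o(1)}$ factor. It remains open whether the answers to Problems~\ref{prob:two} and~\ref{prob:circ} are $\Theta(n^{4/3})$.
\item Theorem~\ref{thm:main} also applies directly to non-overlapping lenses among pseudo-parabolas. Choose a point in each lens, and associate with each curve the red set of points below it and the blue set of points above it. By~\cite{TT}, the resulting $O(n^{4/3+\eps})$ bound carries over to cutting the curves into pseudo-segments. For arbitrary pseudo-circles we have bounded only tangencies, and not all non-overlapping lenses.
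\end{itemize}

\footnotesize
\begin{thebibliography}{99}
\bibitem{digons} E.~Ackerman, G.~Dam\'asdi, B.~Keszegh, R.~Pinchasi and R.~Raffay. The maximum number of digons formed by pairwise intersecting pseudocircles. \emph{Proc.\ SoCG 2025}, LIPIcs 332, article 2.
\bibitem{AK} E.~Ackerman and B.~Keszegh. On the maximum number of tangencies among $1$-intersecting curves. arXiv:2603.11885, 2026.
\bibitem{AKP} E.~Ackerman, B.~Keszegh and D.~P\'alv\"olgyi. Coloring hypergraphs defined by stabbed pseudo-disks and $ABAB$-free hypergraphs. \emph{SIAM J.\ Discrete Math.} 34, 2020. arXiv:1902.08468.
\bibitem{lenses} P.~K.~Agarwal, E.~Nevo, J.~Pach, R.~Pinchasi, M.~Sharir and S.~Smorodinsky. Lenses in arrangements of pseudo-circles and their applications. \emph{J.\ ACM} 51:139--186, 2004.
\bibitem{BMP} P.~Brass, W.~Moser and J.~Pach. \emph{Research Problems in Discrete Geometry}. Springer, 2005.
\bibitem{CZ} T.~M.~Chan and D.~W.~Zheng. Cutting circles and parabolas into fewer pseudosegments. arXiv:2612.08300, 2026.
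\bibitem{CEGSW} K.~L.~Clarkson, H.~Edelsbrunner, L.~J.~Guibas, M.~Sharir and E.~Welzl. Combinatorial complexity bounds for arrangements of curves and spheres. \emph{Discrete Comput.\ Geom.} 5:99--160, 1990.
\bibitem{CS} K.~L.~Clarkson and P.~W.~Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput.\ Geom.} 4:387--421, 1989.
\bibitem{EG} P.~Erd\H{o}s and B.~Gr\"unbaum. Osculation vertices in arrangements of curves. \emph{Geom.\ Dedicata} 1:322--333, 1973.
\bibitem{JJMT} B.~Janzer, O.~Janzer, A.~Methuku and G.~Tardos. Tight bounds for intersection-reverse sequences, edge-ordered graphs, and applications. \emph{J.\ London Math.\ Soc.} 112:e70324, 2025.
\bibitem{KLPS} K.~Kedem, R.~Livne, J.~Pach and M.~Sharir. On the union of Jordan regions and collision-free translational motion amidst polygonal obstacles. \emph{Discrete Comput.\ Geom.} 1:59--71, 1986.
\bibitem{KP19} B.~Keszegh and D.~P\'alv\"olgyi. An abstract approach to polychromatic coloring: shallow hitting sets in $ABA$-free hypergraphs and pseudohalfplanes. \emph{J.\ Comput.\ Geom.} 10, 2019.
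\bibitem{KP} B.~Keszegh and D.~P\'alv\"olgyi. The number of tangencies between two families of curves. \emph{Combinatorica} 43, 2023. arXiv:2111.08787.
\bibitem{MT} A.~Marcus and G.~Tardos. Intersection reverse sequences and geometric applications. \emph{J.\ Combin.\ Theory Ser.\ A} 113:675--691, 2006.
\bibitem{Mat92} J.~Matou\v{s}ek. Reporting points in halfspaces. \emph{Comput.\ Geom.} 2:169--186, 1992.
\bibitem{Mat} J.~Matou\v{s}ek. Near-optimal separators in string graphs. \emph{Combin.\ Probab.\ Comput.} 23:135--139, 2014.
\bibitem{PST} J.~Pach, A.~Suk and M.~Treml. Tangencies between families of disjoint regions in the plane. \emph{Comput.\ Geom.} 45:131--138, 2012.
\bibitem{PR} R.~Pinchasi and R.~Radoi\v{c}i\'c. Topological graphs with no self-intersecting cycle of length 4. \emph{Proc.\ SoCG 2003}.
\bibitem{TT} H.~Tamaki and T.~Tokuyama. How to cut pseudoparabolas into segments. \emph{Discrete Comput.\ Geom.} 19:265--290, 1998.
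\bibitem{WZ} H.~Wang and J.~Zahl. Sticky Kakeya sets and the sticky Kakeya conjecture. arXiv:2210.09581.
\end{thebibliography}

\end{document}
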